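\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Neighborhood complexes and the log-rank conjecture for AND-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two players hold sets $X,Y\subseteq\{1,\ldots,n\}$ and wish to evaluate a Boolean
function $f$ at $X\cap Y$. We prove that $O(\log^4(m+1))$ bits of deterministic
communication suffice, where $m$ is the rank of the matrix $\big(f(X\cap Y)\big)$.
This establishes the log-rank conjecture for AND-functions. An earlier bound of
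A.~Knop, S.~Lovett, S.~McGuire, and W.~Yuan contains a factor $\log n$, which can be
of order $m$. We also remove the dependence on $n$ from their bound for AND-decision
trees and from their lifting theorem. The proofs use a complex on the monomials of $f$, resembling the neighborhood
complex (or Scarf complex), whose dimension turns out to be
small no matter how large $n$ is.
\end{abstract}

\section{Introduction}
Let $f$ be a nonconstant function from the subsets of $[n]=\{1,2,\ldots,n\}$ to
$\{0,1\}$. There are unique integers $c_T$ such that
\[f(X)=\sum_{T\subseteq X}c_T\qquad\text{for all }X\subseteq[n].\]
Equivalently, $f$ is computed on $\{0,1\}^n$ by the polynomial $\sum_T c_T\x^T$, where
$\x^T=\prod_{i\in T}x_i$. Let
\[M(f)=\{T:\ c_T\ne0\},\qquad m=\abs{M(f)},\qquad \lambda=\log(m+1).\]
We call the members of $M(f)$ the \emph{monomials} of $f$. Throughout, $\log$ has base
2, and the constants implied by $O(\cdot)$ are absolute.

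Suppose that Alice knows $X$, Bob knows $Y$, and they want to find $f(X\cap Y)$. This
function of the pair $(X,Y)$ is called an \emph{AND-function}. Let $D(f)$ be the least
number of bits that they must exchange in the worst case, using a deterministic
protocol whose transcript determines the answer. Writing $[P]$ for 1 if $P$ is true and
0 otherwise, we have
\[f(X\cap Y)=\sum_T c_T\,[T\subseteq X]\,[T\subseteq Y].\]
The matrix $\big([T\subseteq X]\big)$ is invertible, so the real rank of
$\big(f(X\cap Y)\big)$ is exactly $m$. A protocol with $D$ bits writes this matrix as a
sum of at most $2^D$ matrices of rank one, and hence $D(f)\ge\log m$.

The log-rank conjecture of L.~Lov\'asz and M.~Saks \cite{LS88} asserts that the
communication complexity of a 0/1 matrix is bounded by a polynomial in the logarithm of
its rank. AND-functions have long been one of its main test cases. They include set
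disjointness, the meet problems in lattices studied in \cite{LS88}, and the functions
with which N.~Nisan and A.~Wigderson \cite{NW95} showed that the polynomial cannot be
linear. Our first theorem proves the conjecture for all of them.

We state it using one more parameter. The \emph{monotone block sensitivity}
$\kappa=\kappa(f)$ is the largest $k$ for which there are pairwise disjoint sets
$B,P_1,\ldots,P_k$ with
\[f(B\cup P_i)\ne f(B)\qquad\text{for }1\le i\le k.\]
Since $f$ is not constant, $\kappa\ge1$. It is known \cite{KLMY21} that
$\kappa=O(\lambda^2)$.

\begin{theorem}\label{Comm}
For every nonconstant $f$,
\[D(f)=O(\kappa\lambda^2).\]
In particular, $D(f)=O\big(\log^4(m+1)\big)$, where $m$ is the rank of
$\big(f(X\cap Y)\big)$.
\end{theorem}

H.~Buhrman and R.~de~Wolf \cite{BdW01} identified the rank with the number of
monomials, and they treated monotone and symmetric $f$. For arbitrary $f$, the best
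earlier bound that we know is
\[D(f)=O(\lambda^5\log n),\]
due to A.~Knop, S.~Lovett, S.~McGuire, and W.~Yuan \cite{KLMY21}, who left open whether
the factor $\log n$ can be removed. This factor matters. A function with $m$ monomials
can have $2^{\Omega(m)}$ variables, no two of which lie in the same monomials (see
Example \ref{ExPartition}), and then the estimate is weaker than the trivial bound
$m+1$.

The protocols of \cite{KLMY21} have a special form. An \emph{AND-decision tree} finds
$f(X)$ by adaptively asking questions of the form ``is $W\subseteq X$?'' Let
$D_\wedge(f)$ be the least depth of such a tree. Alice and Bob can answer one of these
questions about $X\cap Y$ with two bits, so $D(f)\le2D_\wedge(f)$. At the price of a
larger exponent, protocols of this form are enough.

\begin{theorem}\label{Tree}
For every nonconstant $f$,
\[D_\wedge(f)=O(\kappa^3\lambda^5).\]
In particular, $D_\wedge(f)=O\big(\log^{11}(m+1)\big)$ and
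$D_\wedge(f)=O\big(D(f)^8\big)$.
\end{theorem}

Thus $\lambda$, $D(f)$, and $D_\wedge(f)$ are polynomially related, uniformly in $n$.
The corresponding bounds in \cite{KLMY21} are $O(\lambda^5\log n)$ and
$O(D(f)^3\log n)$, and these remain the better ones for $D_\wedge(f)$ when $n$ is
small.

Our setting has a parallel in the work of H.~Scarf and K.~Woods \cite{SW06} on affine
semigroups. They express a series with 0/1 coefficients as a rational function whose
numerator is indexed by the neighborhood complex, each simplex $s$ contributing a term
determined by its coordinatewise maximum, $\max(s)$. A Boolean function gives a series
of the same shape:
\[\sum_{\xi\in\Z^n_{\ge0}}f\big(\{i:\ \xi_i>0\}\big)\,\x^\xi
=\frac{\sum_{T\in M(f)}c_T\x^T}{\prod_i(1-x_i)}.\]
We go in the opposite direction. Starting from the numerator, we build a complex on its
exponents, and we use the fact that the coefficients of the series are 0 or 1 to show
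that this complex has small dimension.

We identify sets with 0/1 vectors, so that $\max(s)$ is the union of the members of
$s$. In the description of D.~Bayer, I.~Peeva, and B.~Sturmfels \cite{BPS98}, the
simplices of the Scarf complex are the collections $s$ whose maximum is shared by no
other collection. We compare $s$ only with the collections adjacent to it. Define the
\emph{neighborhood complex} $S(f)$ to consist of the nonempty $s\subseteq M(f)$ such
that, for each $T\in s$,
\begin{enumerate}
\item deleting $T$ from $s$ changes $\max(s)$, and
\item replacing $T$ by any other monomial of $f$ changes $\max(s)$.
\end{enumerate}
A deletion or replacement that preserves the maximum of a subcollection of $s$ also
preserves $\max(s)$. Therefore $S(f)$ is a simplicial complex.

\begin{example}
The polynomial
\[x_2+x_3-x_1x_2-x_2x_3-x_3x_4+x_1x_4\]
is 0 if the binary sequence $x_1,x_2,x_3,x_4$ is monotone and 1 otherwise. Its
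neighborhood complex has six vertices and two edges, $\{x_1x_2,x_3x_4\}$ and
$\{x_2x_3,x_1x_4\}$. The pair $\{x_1x_2,x_2x_3\}$, for instance, is not an edge, because
$x_2x_3$ may be replaced by $x_3$.
\end{example}

As in the classical complex, each vertex of a simplex needs a coordinate of its own, so
a simplex has at most $n$ vertices. Both theorems rest on a bound that does not involve
$n$.

\begin{lemma}\label{Dim}
Every simplex of $S(f)$ has at most $\kappa(f)$ vertices, and
\[\kappa(f)\le4(\log m+2)^2.\]
\end{lemma}

The estimate for $\kappa(f)$ and its proof are from \cite{KLMY21}. The first assertion
says that a large collection of monomials is far from generic: most of its members tie
with some other monomial once the variables of the remaining members are set to 1. Ties
are removed by a perturbation in \cite{SW06}, whereas here they are the source of
progress, since tied monomials merge. The players can therefore proceed by naming
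monomials, at $\lambda$ bits each, and they never have to name a variable. An analogous
merging of Fourier coefficients, called folding, has been studied for XOR-functions,
where strong statements of this kind are false \cite{HHLO24}.

Section 2 contains examples, including an application to arbitrary finite lattices and
a proof that the exponent 4 in Theorem \ref{Comm} cannot be lowered below 2. Lemma
\ref{Dim} and its probabilistic form are proved in Section 3. We construct the protocol
of Theorem \ref{Comm} in Section 4 and the decision tree of Theorem \ref{Tree} in
Section 5. These last two sections are independent of each other.

\section{Examples}
We begin with a function for which both theorems can be seen directly.

\begin{example}
Theorems \ref{Comm} and \ref{Tree}, with
\[f=x_1-x_1x_2+x_1x_2x_3-\cdots\pm x_1x_2\cdots x_n.\]
\end{example}
This is the parity of the length of the initial run of ones. We have $m=n$, and
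$\kappa=1$, because a block that changes $f(B)$ must contain the first element missing
from $B$. The monomials form a chain, so $S(f)$ has no edges. Binary search along the
chain gives $D_\wedge(f)\le\lceil\lambda\rceil$.

In the next two examples the number of variables can be enormous compared to $m$.

\begin{example}\label{ExLattice}
Theorem \ref{Comm}, for a finite lattice $L$. Let $\varphi:L\to\{0,1\}$ be any
nonconstant function, and let $r$ be the rank of the matrix
$\big(\varphi(a\wedge b)\big)_{a,b\in L}$. Then this matrix has communication complexity
$O\big(\log^4(r+1)\big)$.
\end{example}
To see this, use M\"obius inversion to write $\varphi(a)=\sum_{t\le a}\gamma_t$. Then
$\varphi(a\wedge b)=\sum_t\gamma_t[t\le a][t\le b]$, so $r$ is the number of nonzero
$\gamma_t$. This factorization is classical (see \cite{LS88}). For $X\subseteq L$,
define
\[f(X)=\varphi\Big(\bigwedge_{a\notin X}a\Big)
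=\sum_t\gamma_t\big[\{a:\ t\not\le a\}\subseteq X\big].\]
The function $f$ is Boolean, it has at most $r$ monomials, and its value at
$(L\sm\{a\})\cap(L\sm\{b\})$ is $\varphi(a\wedge b)$. So the log-rank conjecture holds
for every Boolean function of a meet, such as the intersection of two subspaces of a
finite vector space or the common refinement of two partitions.

\begin{example}\label{ExPartition}
Let $F$ be a 0/1 matrix whose ones are partitioned into $k$ rectangles
$A_j\times B_j$. Then $F$ is a submatrix of an AND-function with $m\le4k$.
\end{example}
Here we take one variable for each member of $\Omega=R\sqcup C$, where $R$ and $C$ are
the sets of rows and columns, and we let
\[f=(1-\x^R)(1-\x^C)\sum_{j=1}^k\x^{\Omega\sm(A_j\cup B_j)},\]
reduced using $x_i^2=x_i$. The first two factors vanish unless some row variable and
some column variable are 0. In that case at most one term of the sum is nonzero, because
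the rectangles are disjoint. Thus $f$ is Boolean, and
$f(\Omega\sm\{a,b\})=F(a,b)$ for $a\in R$ and $b\in C$.

For instance, let the rows be the subsets of $[k]$, let the columns be the elements of
$[k]$, and let $F$ record membership, with one rectangle for each column. Then
$m\le4k$, and the $2^k$ row variables lie in different sets of monomials.

M.~G\"o\"os, T.~Pitassi, and T.~Watson \cite{GPW18} construct, for arbitrarily large
$k$, matrices whose ones are partitioned into $k$ rectangles and whose communication
complexity is at least $(\log k)^{2-o(1)}$. By Example \ref{ExPartition} and Theorem
\ref{Comm}, the optimal exponent in the log-rank bound for AND-functions lies between 2
and 4. We do not determine it.

\section{Proof of Lemma \ref{Dim}}
We use the notation $M(g)$, $S(g)$, and $\kappa(g)$ for Boolean functions $g$ on the
subsets of any finite set. If $g$ is constant, then $S(g)$ is empty and $\kappa(g)=0$.

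Given a set $O$ of variables, let $g_O$ be the \emph{restriction}
$g_O(Y)=g(O\cup Y)$, defined for $Y$ disjoint from $O$. Its polynomial is obtained by
setting the variables of $O$ to 1. Hence every monomial of $g_O$ has the form $T\sm O$
with $T\in M(g)$. Clearly $\kappa(g_O)\le\kappa(g)$.

We will need the following theorem of N.~Nisan and M.~Szegedy \cite{NS94}: if $g$ is a
Boolean function of $k$ variables and $g(\{i\})\ne g(\emptyset)$ for every $i$, then the
polynomial of $g$ has degree at least $\sqrt{k/2}$.

\medskip
\noindent{\bf Proof of Lemma \ref{Dim}:} Let $s=\{T_1,\ldots,T_k\}$ be a simplex. Define
\[Z_i=\bigcup_{j\ne i}T_j,\qquad P_i=T_i\sm Z_i,\qquad B=\max(s)\sm\bigcup_iP_i.\]
The sets $B,P_1,\ldots,P_k$ are pairwise disjoint, and each $P_i$ is nonempty by the
first condition in the definition of $S(f)$. Also $B\subseteq Z_i$ and
$T_i\subseteq B\cup P_i$.

Fix $i$, and consider the function $Y\mapsto f(B\cup Y)$ on the subsets of $P_i$. The
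coefficient of $\x^{P_i}$ in its polynomial is
\[\sum_{P_i\subseteq T\subseteq B\cup P_i}c_T.\]
Each $T$ in this sum satisfies $T\cup Z_i=\max(s)$. By the second condition, the only
such $T$ that is a monomial is $T_i$. The sum is therefore $c_{T_i}\ne0$, and the
function is not constant. Choose $Y_i\subseteq P_i$ with $f(B\cup Y_i)\ne f(B)$. The
sets $B,Y_1,\ldots,Y_k$ show that $k\le\kappa(f)$.

For the second assertion, let $B,P_1,\ldots,P_\kappa$ now be as in the definition of
$\kappa$. Substitute 1 for the variables in $B$, a single new variable $y_i$ for those
in $P_i$, and 0 for all others. The result is a Boolean function $g$ with at most $m$
monomials and with $g(\{i\})\ne g(\emptyset)$ for every $i$. Next set each $y_i$ to 0
independently with probability $1/2$. With probability at least $1/2$, at least
$\kappa/2$ variables survive. The probability that a monomial of degree at least
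$\log m+2$ survives is at most $1/4$. So for some outcome at least $\kappa/2$ variables
survive and the degree is less than $\log m+2$. The Nisan--Szegedy theorem gives
$\sqrt{\kappa/4}\le\log m+2$, as required. \hfill$\Box$

\medskip
We will apply the lemma to random collections of monomials. Say that
$T\in M(g)\cup\{\emptyset\}$ is \emph{alone modulo} $Z$ if $T\not\subseteq Z$ and no
monomial $T^*\ne T$ of $g$ has $T^*\sm Z=T\sm Z$.

\begin{lemma}\label{Sample}
Let $d\ge4\kappa(g)$ be a positive integer, let $T_1,\ldots,T_d$ be independent and
identically distributed in $M(g)\cup\{\emptyset\}$, and let
$Z=T_1\cup\cdots\cup T_{d-1}$. If $\mathcal{E}$ is an event that is invariant under
permutations of $T_1,\ldots,T_d$, then
\[\Pr(\mathcal{E}\text{ occurs and }T_d\text{ is alone modulo }Z)
\le\tfrac14\Pr(\mathcal{E}).\]
\end{lemma}
\begin{proof}
Let $I$ be the set of $i$ such that $T_i$ is alone modulo $\bigcup_{j\ne i}T_j$. The
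$T_i$ with $i\in I$ are distinct monomials. A monomial that is alone modulo a set is
alone modulo each of its subsets, so these $T_i$ form a simplex of $S(g)$ whenever $I$
is nonempty. Thus $\abs{I}\le d/4$ for every outcome, by Lemma \ref{Dim}. By symmetry,
$\Pr(\mathcal{E}\text{ and }i\in I)$ does not depend on $i$, and the sum of these $d$
probabilities is at most $(d/4)\Pr(\mathcal{E})$.
\end{proof}

\section{The Protocol}
In this section we prove Theorem \ref{Comm}. Set $d=4\kappa$. At each stage, the players
will know a rectangle $\A\times\B$ that contains their input $(X,Y)$. We attach to each
nonempty rectangle a number $\Phi$ between 0 and $2\lambda$, and we show how to decrease
it by a constant using $O(d\lambda)$ bits.

Let $\Omega=\A\sqcup\B$, so that a set lying in both $\A$ and $\B$ appears twice. For
$V\subseteq\Omega$ and $T\subseteq[n]$, define
\[\iota(V)=\bigcap_{G\in\Omega\sm V}G,\qquad h(V)=f(\iota(V)),\qquad
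N(T)=\{G\in\Omega:\ T\not\subseteq G\},\]
where $\iota(\Omega)=[n]$. The Boolean function $h$ has one variable for each row and
each column, and $f(X\cap Y)=h(\Omega\sm\{X,Y\})$ for $X\in\A$ and $Y\in\B$.

\begin{lemma}\label{H}
Every monomial of $h$ is $N(T)$ for some $T\in M(f)$, and $\kappa(h)\le\kappa$.
\end{lemma}
\begin{proof}
We have $T\subseteq\iota(V)$ if and only if $N(T)\subseteq V$. Therefore
$h(V)=\sum_Tc_T[N(T)\subseteq V]$, which gives the first claim.

Suppose that $V,V_1,\ldots,V_k$ are pairwise disjoint and $h(V\cup V_i)\ne h(V)$ for all
$i$. The map $\iota$ preserves intersections, so any two of the sets
$\iota(V\cup V_i)$ meet in exactly $\iota(V)$. Taking $B=\iota(V)$ and
$P_i=\iota(V\cup V_i)\sm B$ shows that $k\le\kappa$.
\end{proof}

For $N\subseteq\Omega$, write $N'=N\cap\A$ and $N''=N\cap\B$. Call $N$ \emph{proper} if
$N'\ne\A$ and $N''\ne\B$. Let $E$ consist of $\emptyset$ together with the proper
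monomials of $h$, and let
\[E'=\{N':\ N\in E\},\qquad E''=\{N'':\ N\in E\}.\]
A monomial that is not proper is never contained in $\Omega\sm\{X,Y\}$. Hence there are
integers $e_N$ such that, on $\A\times\B$,
\begin{equation}\label{Expand}
f(X\cap Y)=\sum_{N\in E}e_N\,[X\notin N']\,[Y\notin N''].
\end{equation}
Define
\[\Phi(\A\times\B)=\max\big(H(N')+H(N'')\big),\]
where $H$ is Shannon entropy and the maximum is over all probability distributions of
$N\in E$. Since $\abs{E}\le m+1$, we have $0\le\Phi\le2\lambda$.

\begin{lemma}\label{Mono}
Let $\A_1\times\B_1$ be a nonempty subrectangle of $\A\times\B$, with associated sets
$\Omega_1$ and $E_1$. Every member of $E_1$ is $N\cap\Omega_1$ for some $N\in E$, and
\[\Phi(\A_1\times\B_1)\le\Phi(\A\times\B).\]
\end{lemma}
\begin{proof}
The function attached to $\A_1\times\B_1$ is the restriction $h_{\Omega\sm\Omega_1}$. Its
monomials have the form $N\cap\Omega_1$ with $N\in M(h)$, and if $N\cap\Omega_1$ is
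proper for the subrectangle, then $N$ is proper. This proves the first claim. It follows
that every distribution on $E_1$ lifts to one on $E$. Since $N\cap\A_1$ and $N\cap\B_1$
are functions of $N'$ and $N''$, respectively, lifting does not decrease either entropy.
\end{proof}

It is convenient to have a dual description of $\Phi$ in terms of weights.

\begin{lemma}\label{Dual}
Let $\Phi=\Phi(\A\times\B)$.
\begin{enumerate}
\item Let $p$ be a distribution attaining $\Phi$, and let $\alpha$ and $\beta$ be the
resulting distributions of $N'$ and $N''$. Then
\[\alpha(N')\beta(N'')\ge2^{-\Phi}\qquad\text{for all }N\in E,\]
with equality if $p(N)>0$.
\item If $u$ and $v$ are positive functions on $E'$ and $E''$ such that
$u(N')v(N'')\ge2^{-c}$ for all $N\in E$, then
\[\Phi\le c+\log\sum_{E'}u+\log\sum_{E''}v.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Move $p$ along the line segment towards the point mass at $N$. The one-sided derivative
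of $H(\alpha)+H(\beta)$ at the start of the segment is
\[-\log\alpha(N')-\log\beta(N'')-\Phi,\]
which is $+\infty$ if either weight is 0. By maximality this derivative is at most 0.
Its average with respect to $p$ is 0, so it vanishes whenever $p(N)>0$. This proves (1).

For any distribution on $E$, Gibbs' inequality bounds $H(N')$ by the expectation of
$\log\sum u-\log u(N')$, and similarly for $H(N'')$. Adding the two bounds proves (2).
\end{proof}

\begin{lemma}\label{Finish}
If $\Phi(\A\times\B)<4$, then $f(X\cap Y)$ can be computed on $\A\times\B$ with 7 bits.
\end{lemma}
\begin{proof}
By Lemma \ref{Dual}, each $N\in E$ has $\alpha(N')>1/4$ or $\beta(N'')>1/4$. At most
three members of $E'$ and three members of $E''$ have such a weight. Grouping the terms
of (\ref{Expand}) according to these six sets shows that the matrix has rank at most 6.
A row is then determined by its entries in at most six fixed columns. Alice sends those
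entries, and Bob announces the answer.
\end{proof}

The next lemma is the main step. For $W\subseteq[n]$, let
\[\A_W=\{X\in\A:\ W\subseteq X\},\qquad\B_W=\{Y\in\B:\ W\subseteq Y\}.\]

\begin{lemma}\label{Drop}
If $\Phi=\Phi(\A\times\B)\ge4$, then there is a union $W$ of $d-1$ members of
$M(f)\cup\{\emptyset\}$ such that $\A_W$ and $\B_W$ are nonempty and
\[\min\big\{\Phi(\A_W\times\B),\ \Phi(\A\times\B_W)\big\}\le\Phi-\log\tfrac87.\]
\end{lemma}
\begin{proof}
Take $p$, $\alpha$, and $\beta$ as in Lemma \ref{Dual}.

Given a proper set $Z$, partition $E'$ into classes according to the value of
$N'\sm Z$. Discard the class with $N'\sm Z=\A\sm Z$, if there is one. From each
remaining class take the largest weight $\alpha$ of a member, and let $a(Z)$ be the sum
of these weights. Then
\begin{equation}\label{Merge}
\Phi\big((\A\sm Z)\times\B\big)\le\Phi+\log a(Z).
\end{equation}
Indeed, by Lemma \ref{Mono}, each member of the set $E_1$ of this subrectangle has the
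form $(N'\sm Z)\sqcup N''$, where $N\in E$ and the class of $N'$ was not discarded. So
Lemma \ref{Dual}(2) applies with $c=\Phi$, with $v=\beta$, and with $u(N'\sm Z)$ equal
to the largest weight in the class of $N'$.

Call a member of $E'$ \emph{dominated} if its class was discarded, or if its class has
another member of at least the same weight. We claim that
\begin{equation}\label{Dominated}
\text{the dominated members of $E'$ have total weight at most }2\big(1-a(Z)\big).
\end{equation}
The discarded class contributes its whole weight to $1-a(Z)$. Any other class, with
total weight $w$ and largest weight $w_0$, contributes $w-w_0$. Its dominated members
have weight $w-w_0$ if $w_0$ is attained only once, and weight $w\le2(w-w_0)$ otherwise.
This proves the claim. Define $b(Z)$ and the dominated members of $E''$ in the same way,
using $\beta$. The analogues of (\ref{Merge}) and (\ref{Dominated}) hold for them.

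Now choose $N_1,\ldots,N_d$ independently from $p$, and let
$Z=N_1\cup\cdots\cup N_{d-1}$. Let $\mathcal{C}$ be the event that $Z$ is proper. It has
positive probability, since it occurs when the $N_i$ are all equal. Let
$\mathcal{E}\subseteq\mathcal{C}$ be the event that $Z\cup N_d$ is proper. Conditional
on $\mathcal{C}$, each of the following has probability at most $1/4$:
\begin{enumerate}
\item[(i)] $\mathcal{E}$ occurs and $N_d$ is alone modulo $Z$, with respect to $h$;
\item[(ii)] $N_d=\emptyset$.
\end{enumerate}
For (i), this follows from Lemmas \ref{Sample} and \ref{H}. For (ii), note that $N_d$ is
independent of $\mathcal{C}$, and that if $p(\emptyset)>0$, then
$p(\emptyset)^2\le\alpha(\emptyset)\beta(\emptyset)=2^{-\Phi}\le1/16$.

Suppose that $\mathcal{C}$ occurs but neither (i) nor (ii) does. We show that $N_d'$ or
$N_d''$ is dominated. If $\mathcal{E}$ fails, then one of them lies in a discarded
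class. If $\mathcal{E}$ occurs, then $N_d$ is nonempty and not alone, so there is an
$N\in M(h)\cup\{\emptyset\}$ with
\[N\ne N_d\qquad\text{and}\qquad N\sm Z=N_d\sm Z.\]
This $N$ is contained in the proper set $Z\cup N_d$, so it belongs to $E$. Since
$p(N_d)>0$, Lemma \ref{Dual}(1) gives
\[\alpha(N')\beta(N'')\ge\alpha(N_d')\beta(N_d'')>0.\]
If $N''=N_d''$, then $N'\ne N_d'$ and $\alpha(N')\ge\alpha(N_d')$, so $N_d'$ is
dominated. The case $N'=N_d'$ is symmetric. If both parts differ, then at least one
factor on the left is as large as the corresponding factor on the right, and that part
of $N_d$ is dominated.

Conditional on $\mathcal{C}$, therefore, $N_d'$ or $N_d''$ is dominated with probability
at least $1/2$. As $N_d$ is independent of $Z$, (\ref{Dominated}) shows that some proper
outcome $Z$ satisfies
\[2\big(1-a(Z)\big)+2\big(1-b(Z)\big)\ge\tfrac12.\]
Hence $a(Z)\le7/8$ or $b(Z)\le7/8$. By Lemma \ref{H}, we may write $N_i=N(T_i)$ with
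$T_i\in M(f)\cup\{\emptyset\}$. Let $W=T_1\cup\cdots\cup T_{d-1}$. Then $Z=N(W)$, so
$\A_W=\A\sm Z$ and $\B_W=\B\sm Z$, and both are nonempty. The lemma follows from
(\ref{Merge}) or its analogue for $\B$.
\end{proof}

It remains to deal with the inputs that do not contain $W$. We do so by removing rows
and columns one batch at a time. Similar removal arguments appear in the protocol of
M.~Yannakakis \cite{Y91} for cliques and independent sets and in the work of
R.~Impagliazzo and R.~Williams \cite{IW10}.

\medskip
\noindent{\bf Proof of Theorem \ref{Comm}:} We describe one round of the protocol,
starting from a rectangle $R_0$ known to contain $(X,Y)$.

Without communicating, both players construct the same sequence
$R_0\supseteq R_1\supseteq\cdots$. As long as $R_{k-1}$ is nonempty and
$\Phi(R_{k-1})\ge4$, they apply Lemma \ref{Drop} to $R_{k-1}$. This gives a set $W_k$
and a rectangle $Q_k$ with
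\[\Phi(Q_k)\le\Phi(R_{k-1})-\log\tfrac87\le\Phi(R_0)-\log\tfrac87.\]
Either $Q_k$ consists of the rows of $R_{k-1}$ that contain $W_k$, in which case we call
$k$ a \emph{row step}, or it consists of the columns that contain $W_k$, and $k$ is a
\emph{column step}. They set $R_k=R_{k-1}\sm Q_k$, which is again a rectangle.

After step $k$, either no row or no column contains $W_k$. Lemma \ref{Drop} always
supplies a set contained in both a row and a column, so $W_k$ is never used again. The
sequence therefore stops at some $R_\ell$ with $\ell\le(m+1)^{d-1}$.

Alice now sends the first row step $k$ with $W_k\subseteq X$, or says that there is
none. Bob does the same for column steps and $Y$. This takes
$2\lceil\log(\ell+1)\rceil\le2d\lambda$ bits. If some index is sent, let $k$ be the
smallest one. Neither $X$ nor $Y$ was removed before step $k$, so $(X,Y)\in Q_k$, and
the next round starts from $Q_k$. If no index is sent, then $(X,Y)\in R_\ell$. In that
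case $R_\ell$ is nonempty, so $\Phi(R_\ell)<4$, and the players finish by Lemma
\ref{Finish}.

Every round but the last decreases $\Phi$ by at least $\log\frac87>\frac16$. Hence there
are at most $12\lambda+1$ rounds, and
\[D(f)\le(12\lambda+1)\cdot8\kappa\lambda+7=O(\kappa\lambda^2).\]
By Lemma \ref{Dim}, this is $O(\lambda^4)$. \hfill$\Box$

\section{The Decision Tree}
We now have a single unknown set $X$, and we call the variables outside $X$
\emph{zeros}. In \cite{KLMY21}, binary search is used to locate a zero that lies in many
monomials, and this is where the factor $\log n$ arises. We instead locate a set that
contains a zero and is contained in many monomials, and we never find out which of its
elements is the zero. There will be few enough candidates for this set that the search
is short.

Fix the parameters
\[d=4\kappa,\qquad r=\lceil6\lambda\rceil,\qquad t=rd,\qquad\delta=\frac1{4t},\qquad
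q_0=\lceil4t\lambda\rceil,\qquad\varepsilon=\frac1{4dq_0}.\]
Note that $\varepsilon\le\delta$.

A \emph{state} is a list $(O;U_1,\ldots,U_q)$ of subsets of $[n]$ with
$U_j\not\subseteq O$ for all $j$. It \emph{describes} $X$ if
\[O\subseteq X\qquad\text{and}\qquad U_j\not\subseteq X\quad\text{for all }j.\]
A monomial of the restriction $f_O$ is \emph{live} if it is nonempty and contains none
of the sets $U_j\sm O$. Let $L$ be the set of live monomials.

\begin{lemma}\label{Live}
If $L$ is empty, then $f(X)=f(O)$ for every $X$ described by the state. Moreover,
$\abs{L}$ does not increase when we pass to another state by enlarging $O$, by shrinking
some $U_j$, or by adding a set to the list $U_1,\ldots,U_q$.
\end{lemma}
\begin{proof}
If the state describes $X$, then each $U_j\sm O$ contains a zero. So every nonempty
monomial of $f_O$ that is contained in $X$ is live, which gives the first claim.

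Suppose that $O$ is enlarged to $O^*$. A live monomial of $f_{O^*}$ has the form
$T\sm O^*$ with $T\in M(f_O)$. This $T$ is live in the old state, because
$T\supseteq U_j\sm O$ would imply $T\sm O^*\supseteq U_j\sm O^*$. Hence $\abs{L}$ does
not increase. The other two operations can only delete members of $L$.
\end{proof}

Suppose that $L$ is nonempty. In the following definition, $W$ stands for a union of
fewer than $t$ live monomials, possibly of none. A \emph{cut} is a nonempty set $C$ of
one of two kinds:
\begin{enumerate}
\item $C=(U_j\sm O)\sm W$ for some $j$, and $C$ is contained in at least
$\varepsilon\abs{L}$ live monomials;
\item $C=(T\bigtriangleup T^*)\sm W$ for some $T,T^*\in L\cup\{\emptyset\}$, and $C$ is
contained in at least $\delta\abs{L}$ live monomials.
\end{enumerate}
Here $\bigtriangleup$ denotes symmetric difference. Every cut is disjoint from $O$.

\begin{lemma}\label{Cut}
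Every state with $L\ne\emptyset$ and $q\le q_0$ has a cut.
\end{lemma}

The idea is that, without a cut, any given pair of live monomials is unlikely to merge
when we set random monomials to 1. Lemma \ref{Sample} says that many pairs do merge. So
each new random choice merges new pairs, and the merged classes grow faster than is
possible.

\begin{proof}
Suppose that there is no cut. Let $T_1,T_2,\ldots$ be independent and uniform in $L$. If
a fixed nonempty set $P$ is covered by $T_1\cup\cdots\cup T_t$, then at some step
$i\le t$ the set $P\sm(T_1\cup\cdots\cup T_{i-1})$ is nonempty and contained in $T_i$.
When $P=T\bigtriangleup T^*$, this has probability at most $\delta$ for each $i$, as
there is no cut of the second kind. Thus, for distinct $T,T^*\in L\cup\{\emptyset\}$,
\begin{equation}\label{Pair}
\Pr\big(T\bigtriangleup T^*\subseteq T_1\cup\cdots\cup T_t\big)\le t\delta=\tfrac14.
\end{equation}
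In the same way, the absence of cuts of the first kind gives
\begin{equation}\label{Consistent}
\Pr\big(U_j\sm O\subseteq T_1\cup\cdots\cup T_d\text{ for some }j\big)
\le qd\varepsilon\le\tfrac14.
\end{equation}

For any set $Z$, partition $L$ into \emph{classes modulo} $Z$ according to the value of
$T\sm Z$. Now let $Z=T_1\cup\cdots\cup T_{d-1}$. Each of the following events has
probability at most $1/4$:
\begin{enumerate}
\item[(i)] $T_d\subseteq Z$, by (\ref{Pair}) with $T^*=\emptyset$, after conditioning on
$T_d$;
\item[(ii)] $T_d$ is alone modulo $Z$, by Lemma \ref{Sample} applied to $f_O$;
\item[(iii)] $Z\cup T_d$ contains some $U_j\sm O$, by (\ref{Consistent}).
\end{enumerate}
If none of them occurs, then there is a monomial $T^*\ne T_d$ of $f_O$ with
$T^*\sm Z=T_d\sm Z\ne\emptyset$. It is contained in $Z\cup T_d$, and so it is live. We
conclude that, in expectation, at least $\abs{L}/4$ members of $L$ lie in classes modulo
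$Z$ that have two or more elements.

Take independent copies $Z_1,\ldots,Z_r$ of $Z$. Let $Y_0=\emptyset$ and
$Y_i=Z_1\cup\cdots\cup Z_i$, and define
\[\Psi_i=\sum_{T\in L}\log\abs{\text{class of $T$ modulo $Y_i$}}.\]
Then $0\le\Psi_i\le\lambda\abs{L}$. Choose a permutation $\pi_i$ of $L$, depending only
on $Z_i$, whose cycles are the classes modulo $Z_i$. Let $\nu_i$ be the number of
$T\in L$ such that $T$ and $\pi_i(T)$ lie in different classes modulo $Y_{i-1}$.

In expectation, $\pi_i$ moves at least $\abs{L}/4$ elements. The set $Y_{i-1}$ is
independent of $\pi_i$, and it is a union of at most $t$ independent uniform members of
$L$. Conditioning on $\pi_i$ and applying (\ref{Pair}) to each pair $T\ne\pi_i(T)$, we
obtain
\[\mathbb{E}(\nu_i)\ge\tfrac34\cdot\tfrac14\abs{L}=\tfrac3{16}\abs{L}.\]

Let $K$ be a class modulo $Y_{i-1}$, and let $\theta$ be the fraction of its members
that $\pi_i$ sends outside $K$. The set $K\cup\pi_i(K)$ has $(1+\theta)\abs{K}$ elements
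and lies in a single class modulo $Y_i$. The members of $K$ therefore contribute at
least $\abs{K}\log(1+\theta)\ge\theta\abs{K}$ to $\Psi_i-\Psi_{i-1}$. Summing over $K$
gives $\Psi_i-\Psi_{i-1}\ge\nu_i$. But then
\[\lambda\abs{L}\ge\mathbb{E}(\Psi_r)\ge\tfrac3{16}r\abs{L}\ge\tfrac98\lambda\abs{L},\]
which is a contradiction.
\end{proof}

For the last assertion of Theorem \ref{Tree}, we need to bound $\kappa$ by $D(f)$. As in
\cite{KLMY21}, this is done by a reduction from unique disjointness.

\begin{lemma}\label{Udisj}
We have $\kappa\log\frac32\le D(f)$.
\end{lemma}
\begin{proof}
Let $B,P_1,\ldots,P_\kappa$ be as in the definition of $\kappa$. For
$I\subseteq[\kappa]$, set $X_I=B\cup\bigcup_{i\in I}P_i$. Then $f(X_I\cap X_J)$ equals
$f(B)$ if $I\cap J=\emptyset$ and differs from $f(B)$ if $\abs{I\cap J}=1$. So a
protocol covers the $3^\kappa$ disjoint pairs $(I,J)$ by at most $2^{D(f)}$ rectangles,
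none of which contains a pair with $\abs{I\cap J}=1$. V.~Kaibel and S.~Weltge
\cite{KW15} prove that a rectangle with no such pair contains at most $2^\kappa$
disjoint pairs. Hence $2^{D(f)}\ge(3/2)^\kappa$.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{Tree}:} We maintain a state that describes $X$,
beginning with $O=\emptyset$ and $q=0$. If there are no live monomials, we output
$f(O)$. Otherwise we carry out the following round, assuming for the moment that
$q\le q_0$.

First, without asking any questions, we construct a chain
$O=O_0\subset O_1\subset\cdots\subset O_\ell$. As long as $(O_{k-1};U_1,\ldots,U_q)$ is
a state with a live monomial, we choose one of its cuts, $C_k$, by Lemma \ref{Cut}, and
we set $O_k=O_{k-1}\cup C_k$.

To bound $\ell$, recall that the monomials of $f_{O_{k-1}}$ have the form $T\sm O_{k-1}$
with $T\in M(f)$. Therefore $C_k=\widehat{C}_k\sm O_{k-1}$, where
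\[\widehat{C}_k=U_j\sm(T_1\cup\cdots\cup T_t)\qquad\text{or}\qquad
\widehat{C}_k=(T\bigtriangleup T^*)\sm(T_1\cup\cdots\cup T_t),\]
with $T,T^*,T_1,\ldots,T_t\in M(f)\cup\{\emptyset\}$. The set $\widehat{C}_k$ is
contained in $O_k$ but not in $O_{k-1}$, so these sets are distinct. It follows that
\[\ell\le\big(q_0+(m+1)^2\big)(m+1)^t.\]

Next we use binary search to find the largest $k$ with $O_k\subseteq X$. This takes
$\lceil\log(\ell+1)\rceil=O(t\lambda)$ questions. The list $(O_k;U_1,\ldots,U_q)$ is
then a state that describes $X$. If $k=\ell$, then this state has no live monomials,
because the construction stopped there, and we output $f(O_\ell)$. If $k<\ell$, then
$C_{k+1}\not\subseteq X$. We replace $O$ by $O_k$, and we record $C_{k+1}$ as follows:
\begin{enumerate}
\item if $C_{k+1}$ was chosen as a cut of the first kind, arising from $U_j$, we replace
$U_j$ by its subset $C_{k+1}$;
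\item if it was chosen as a cut of the second kind, we add it to the list as $U_{q+1}$.
\end{enumerate}
The new state describes $X$, and the monomials that contain $C_{k+1}$ are no longer
live. Together with Lemma \ref{Live}, this shows that the round multiplies $\abs{L}$ by
at most $1-\varepsilon$ in the first case and by at most $1-\delta$ in the second.

Only the second case increases $q$. So at the start of any round we have
$1\le\abs{L}\le m(1-\delta)^q$, and hence $q\le\delta^{-1}\ln m\le q_0$. This justifies
our assumption. Since $\varepsilon\le\delta$, the total number of rounds is at most
\[1+\varepsilon^{-1}\ln m=O(dq_0\lambda)=O(\kappa^2\lambda^3).\]
Each round asks $O(t\lambda)=O(\kappa\lambda^2)$ questions, and so
$D_\wedge(f)=O(\kappa^3\lambda^5)$. By Lemma \ref{Dim}, this is $O(\lambda^{11})$. By
Lemma \ref{Udisj} and the inequality $\lambda\le D(f)+1$, it is also
$O\big(D(f)^8\big)$. \hfill$\Box$

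\end{document}
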